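\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{quesF}{Question F}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ex}[thm]{Example}
\newtheorem*{settX}{Setting [X]}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\frr}{\mathfrak{r}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{abstract}
The double-coset property of a totally disconnected locally compact group says that one particular matrix coefficient vanishes at infinity. We determine when all of them do, for groups whose double cosets factorise along paths in a graph. If such a group has no compact open normal subgroup, then it has the Howe--Moore property if, and only if, all its proper open subgroups are compact. Our results cover (P)-closed actions on trees and Weyl-transitive actions on buildings. In particular, the Howe--Moore property holds for the Burger--Mozes group $U(F)^+$ whenever $F$ is primitive and not regular, and for the simple complete Kac--Moody groups of compact hyperbolic type over finite fields. These appear to be the first examples that come neither from algebraic groups nor from $2$-transitive actions on the boundary of a tree. The proof replaces the Mautner phenomenon by a convergence theorem for products of orthogonal projections.
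\end{abstract}

\title[Double cosets and the Howe--Moore property]{Double cosets and the Howe--Moore property\\ for groups acting on trees and buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection*{Background and motivation}
Let $G$ be a totally disconnected locally compact (t.d.l.c.) group with a compact open subgroup $K$. Following I.~Castellano, G.~Chinello and T.~Weigel~\cite{ccw}, the group $G$ has the \emph{double-coset property} if, for each $n$, only finitely many double cosets $KgK$ consist of exactly $n$ cosets of $K$. One then studies the series
\[
\zeta_{G,K}(s)=\sum_{KgK\in K\backslash G/K}|KgK/K|^{-s}.
\]
B.~Marchionna~\cite{mar} characterised this property, and computed $\zeta_{G,K}$, for actions on trees that are (P)-closed or weakly locally $\infty$-transitive. What makes both cases tractable is that double cosets factorise along the geodesics of the tree.

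These results concern a single matrix coefficient. Assume that $G$ is unimodular, normalise the Haar measure so that $K$ has measure $1$, and let $\gamma$ be the representation of $G$ on $L^2(G)$ by conjugation. Then
\[
\ip{\gamma(g)1_K}{1_K}=|KgK/K|^{-1}
\quad\text{and}\quad
\int_G\ip{\gamma(g)1_K}{1_K}^{s+1}\,dg=\zeta_{G,K}(s).
\]
So the double-coset property says that this coefficient vanishes at infinity, and the convergence of $\zeta_{G,K}$ says that some power of it is integrable. The present paper asks when the same holds for \emph{all} unitary representations.

A unitary representation is \emph{mixing} if all its matrix coefficients vanish at infinity. The group $G$ has the \emph{Howe--Moore property} if every unitary representation without non-zero invariant vectors is mixing. Every ergodic probability-measure-preserving action of such a group is mixing, a fact on which much of homogeneous dynamics rests.

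R.~Howe and C.~Moore~\cite{hm} established the property for simple algebraic groups over local fields. A.~Lubotzky and S.~Mozes~\cite{lm} treated the type-preserving automorphism group of a regular tree. M.~Burger and S.~Mozes~\cite{bm2} extended this to the topologically simple closed subgroups that are $2$-transitive on the boundary. To the best of our knowledge, and up to compact normal subgroups, no other non-compact t.d.l.c.~examples were known; see~\cite{ccltv,cio1,bg}. The usual proofs combine Mautner's lemma with a Cartan decomposition $G=KAK$, where $A$ is abelian. They are therefore confined to groups with very few double cosets.

There is an easy necessary condition: every proper open subgroup must be compact (cf.~Lemma~\ref{lem:nec}). Two well-known families of simple groups satisfy it while having exponentially many double cosets of a given length. The first consists of the Burger--Mozes groups $U(F)^+$ with $F$ primitive, not regular and not $2$-transitive (P.-E.~Caprace and T.~De~Medts~\cite{cdm}). The second consists of the complete Kac--Moody groups of compact hyperbolic type (P.-E.~Caprace and T.~Marquis~\cite{cm}). We show that the necessary condition is sufficient in a class containing both families.

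\subsection*{The main theorem}
We isolate the factorisation of double cosets in the following form.

\begin{defn}\label{defn:fact}
Let $G$ act on a connected locally finite graph $X$ with compact open vertex stabilisers and finitely many orbits of vertices. For each vertex $x$ let $C_x$ be an open subgroup of $G_x$, and assume that $C_{gx}=gC_xg^{-1}$ for all $g\in G$. A path $(x_0,\ldots,x_n)$ in $X$ is \emph{multiplicative} if
\[
C_{x_0}C_{x_1}\cdots C_{x_n}=C_{x_0}C_{x_n}.
\]
The group $G$ has the \emph{factorisation property} if $X$ and $(C_x)$ can be chosen so that any two vertices are joined by a multiplicative path.
\end{defn}

For instance, let $G$ be transitive on the vertices and $C_x=G_x$. The condition then says that each double coset is a product $KgK=Ks_1Ks_2K\cdots Ks_nK$, where the $s_i$ are taken from a fixed finite set.

\begin{thmA}
Let $G$ be a t.d.l.c.~group with the factorisation property and with no compact open normal subgroup. Then $G$ has the Howe--Moore property if, and only if, every proper open subgroup of $G$ is compact.
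\end{thmA}

Every finitely generated discrete group has the factorisation property. The hypothesis on normal subgroups sets aside the discrete case, about which we prove nothing.

\subsection*{Groups acting on trees}
\begin{conv}\label{conv:tree}
Trees are locally finite and have at least one edge. A t.d.l.c.~group acting on a tree is assumed to act without edge inversions, with compact open vertex stabilisers and with finite quotient graph.
\end{conv}

The $(\mathrm P_k)$-closed actions of C.~Banks, M.~Elder and G.~Willis~\cite{bew} and the weakly locally $\infty$-transitive actions of~\cite{mar} are recalled in Section~\ref{sus:trees}. The $(\mathrm P_1)$-closed actions are the (P)-closed ones.

\begin{thmB}
Let $(G,T)$ be an action on a tree that is weakly locally $\infty$-transitive or $(\mathrm P_k)$-closed for some $k\geq1$. Then $G$ has the Howe--Moore property if, and only if, every proper open subgroup of $G$ is compact. If this is so and the action is $(\mathrm P_k)$-closed, then every ergodic probability-measure-preserving action of $G$ is mixing of all orders.
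\end{thmB}

For (P)-closed actions the criterion can be read off from the local actions. Given a transitive group $F\leq\Sym(d)$, $d\geq3$, let $U(F)$ be the universal group of Burger and Mozes~\cite{bm1}. We write $U(F)^+$ for its subgroup preserving the bipartition of the $d$-regular tree. If $F$ is primitive and not regular, this is the usual simple subgroup generated by the edge stabilisers.

\begin{corC}
Let $(G,T)$ be a \emph{(P)}-closed action in which the stabilisers of adjacent vertices are incomparable. Then $G$ has the Howe--Moore property if, and only if, $G\backslash T$ consists of two vertices joined by one edge pair and both local actions are primitive and not regular. In particular, $U(F)^+$ has the Howe--Moore property if, and only if, $F$ is primitive and not regular.
\end{corC}

C.~Ciobotaru~\cite{cio2} proved a relative form of the property for the groups $U(F)^+$ with $F$ primitive. A version of that preprint also announces that the full property fails when $F$ is not $2$-transitive. That announcement is incompatible with Corollary~C, whose proof is elementary and uses nothing from~\cite{cio2}.

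If $F$ is not $2$-transitive, then $U(F)^+$ is not of type~I, by a theorem of C.~Houdayer and S.~Raum~\cite{hr}. So the Howe--Moore property does not imply type~I. By contrast, C.~Houdayer and B.~Morando~\cite{hmo} have recently shown that boundary-$2$-transitive groups are of type~I.

\subsection*{Groups acting on buildings}
A representation is \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. Buildings are assumed to have finite rank, and actions on them to be type-preserving.

\begin{thmD}
Let $\Delta$ be a thick locally finite building of type $(W,S)$, with $W$ infinite and irreducible. Let $G$ be a t.d.l.c.~group acting Weyl-transitively on $\Delta$ with compact open chamber stabilisers. Then the following are equivalent:
\begin{itemize}
\item[(i)] every weakly mixing representation of $G$ is mixing;
\item[(ii)] every open subgroup of $G$ is compact or has finite index;
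\item[(iii)] $W_J$ is finite for every proper subset $J\subset S$, that is, $(W,S)$ is affine or compact hyperbolic.
\end{itemize}
If $G$ is topologically simple, these conditions are equivalent to the Howe--Moore property.
\end{thmD}

No Moufang condition is assumed. In the affine case we obtain a new proof of the non-Archimedean Howe--Moore theorem. In the compact hyperbolic case we obtain new examples, namely the simple complete Kac--Moody groups of that type over finite fields (cf.~Example~\ref{ex:km}). They act properly and cocompactly on hyperbolic buildings of dimension $2$, $3$ or $4$.

In the presence of Kazhdan's property~(T) the decay is uniform, and there is a statement for Coxeter groups of any type.

\begin{thmE}
Let $G$ be a t.d.l.c.~group acting Weyl-transitively, with compact open chamber stabilisers, on a thick locally finite building. Assume that the stabiliser of every non-spherical residue has property~\emph{(T)}. Fix a chamber $o$, and let $d$ be the gallery distance. Then there are $c>0$ and $0<\theta<1$ such that every representation $\pi$ of $G$ satisfies exactly one of the following:
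\begin{itemize}
\item[(a)] some non-compact open subgroup of $G$ fixes a non-zero vector;
\item[(b)] for all $g\in G$ and all smooth unit vectors $v,w$,
\[
|\ip{\pi(g)v}{w}|\leq c\,\big(r(v)r(w)\big)^{1/4}\,\theta^{\,d(o,go)},
\]
where $r(v)$ is the dimension of the span of $\pi(G_o)v$.
\end{itemize}
In case \emph{(b)} these coefficients lie in $L^p(G)$ for some $p<\infty$ that depends only on $G$.
\end{thmE}

By J.~Dymara and T.~Januszkiewicz~\cite{dj}, the hypothesis holds for complete Kac--Moody groups over sufficiently large finite fields whose Coxeter matrix has no infinite entry. For these groups, Theorem~E is an analogue of M.~Cowling's theorem~\cite{cow} on simple Lie groups with property~(T).

We do not know whether the factorisation property can be dispensed with.

\begin{quesF}
Does the first assertion of Theorem~B hold for every action as in Convention~\ref{conv:tree}?
\end{quesF}

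\subsection*{The method}
Let $P_x$ be the orthogonal projection onto the $C_x$-fixed vectors of a representation. Along a multiplicative path one has $P_{x_n}P_{x_0}=P_{x_n}\cdots P_{x_1}P_{x_0}$. The decay of matrix coefficients thus becomes a question about the norm convergence of long products of projections.

Such products need not converge in norm, even if only three projections are involved~\cite{km}. M.~Sakai~\cite{sak} proved that they do converge if there are finitely many projections and each recurs with bounded gaps. Our Theorem~\ref{thm:proj} is modelled on that result, including the use of the divergence of the harmonic series. In our situation there are infinitely many projections and none of them need recur. We use the group to move each step back to a bounded region, and control the effect of these moves by a bilinear estimate (cf.~Lemma~\ref{lem:bil}).

The passage from $C_x$-fixed vectors to arbitrary ones uses the representation $\pi\otimes\bar\pi$, a familiar device in this subject (cf.~\cite{cow}).

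\subsection*{Structure of the paper}
Section~\ref{s:prel} fixes the notation. In Section~\ref{s:mult} we verify the factorisation property for groups acting on trees and buildings. Section~\ref{s:proj} contains the convergence theorem, from which Theorem~A is deduced in Section~\ref{s:hm}. Theorem~B and Corollary~C are proved in Section~\ref{s:trees}, and Theorems~D and~E in Section~\ref{s:build}.

\section{Notation and preliminaries}\label{s:prel}

\subsection{Representations}
Throughout, $G$ is a t.d.l.c.~group. A \emph{representation} $(\pi,\caH)$ is a strongly continuous unitary representation on a complex Hilbert space. A vector is \emph{smooth} if its stabiliser is open. For a compact subgroup $C$, the orthogonal projection onto the $C$-fixed vectors is $\int_C\pi(k)\,dk$, where $dk$ is the Haar probability measure of $C$.

We realise $\pi\otimes\bar\pi$ on the Hilbert--Schmidt operators on $\caH$, where $g$ acts by $A\mapsto\pi(g)A\pi(g)^{-1}$. The Hilbert--Schmidt norm is written $\|\cdot\|_2$. The following facts are standard (cf.~\cite[Appendix~A]{bhv} for~(ii)).

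\begin{fact}\label{fact:rep}
\begin{itemize}
\item[(i)] The smooth vectors are dense. In particular, a finite-dimensional representation has open kernel.
\item[(ii)] A representation $\pi$ is weakly mixing if, and only if, $\pi\otimes\bar\pi$ has no non-zero invariant vector.
\end{itemize}
\end{fact}

\begin{lem}\label{lem:nec}
If every weakly mixing representation of $G$ is mixing, then every open subgroup is compact or has finite index. If $G$ has the Howe--Moore property, then every proper open subgroup is compact.
\end{lem}

\begin{proof}
Let $O$ be a proper non-compact open subgroup. A representation with a non-zero $O$-fixed vector is not mixing. If $O$ has infinite index, consider $\ell^2(G/O)$. An invariant projection of finite rank has constant diagonal entries and finite trace, so it vanishes. Hence $\ell^2(G/O)$ is weakly mixing, and it has a non-zero $O$-fixed vector. If $O$ has finite index, the orthogonal complement of the constants in $\ell^2(G/O)$ has a non-zero $O$-fixed vector but no non-zero $G$-fixed vector.
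\end{proof}

\subsection{Graphs with local subgroups}
\begin{settX}
Let $G$, $X$ and $(C_x)$ be as in the first two sentences of Definition~\ref{defn:fact}. Denote by $d$ the graph distance on $X$, and fix a vertex $o$.
\end{settX}

In this setting $G$ is compactly generated, and it has finitely many orbits on the paths of any given length. For finite sets of vertices $\Omega$ and $\Omega'$, the set $\{g\in G\mid g\Omega\cap\Omega'\neq\emptyset\}$ is compact. In particular, $d(o,go)\to\infty$ as $g\to\infty$.

For a set or sequence $\Phi$ of vertices, let $C(\Phi)$ be the subgroup generated by the $C_x$ with $x$ in $\Phi$. We call $\Phi$ \emph{generating} if $C(\Phi)=G$. Given a representation $(\pi,\caH)$, let $P_x$ be the orthogonal projection onto the $C_x$-fixed vectors. For finite non-empty $\Phi$ and $v\in\caH$, put
\[
D_\Phi(v):=\max_{x\in\Phi}\|v-P_xv\|.
\]
Since $\pi(g)P_x\pi(g)^{-1}=P_{gx}$, we have $D_{g\Phi}(\pi(g)v)=D_\Phi(v)$.

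\section{Multiplicative paths}\label{s:mult}
We first collect the formal properties of multiplicative paths. We then show that geodesics in trees and minimal galleries in buildings are multiplicative.

\begin{lem}\label{lem:mult}
Assume Setting~\emph{[X]}, and let $(x_0,\ldots,x_n)$ be a path.
\begin{itemize}
\item[(i)] If $C_{x_j}\subseteq C_{x_0}C_{x_{j+1}}$ for all $0<j<n$, then the path is multiplicative.
\item[(ii)] If the path is multiplicative, then $P_{x_n}\cdots P_{x_1}P_{x_0}=P_{x_n}P_{x_0}$ in every representation.
\item[(iii)] If the path is multiplicative, then $x_0$ and $x_n$ are joined by a multiplicative path without repeated vertices.
\end{itemize}
\end{lem}

\begin{proof}
(i) By induction, $C_{x_0}\cdots C_{x_{j+1}}=C_{x_0}C_{x_j}C_{x_{j+1}}=C_{x_0}C_{x_{j+1}}$.

(ii) The operator $P_{x_0}P_{x_1}\cdots P_{x_n}$ is an average of operators $P_{x_0}\pi(g)P_{x_n}$ with $g\in C_{x_1}\cdots C_{x_{n-1}}\subseteq C_{x_0}C_{x_n}$. Each of these equals $P_{x_0}P_{x_n}$. Now take adjoints.

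(iii) Deleting a closed subpath gives a shorter path with the same endpoints. Its product set lies between $C_{x_0}C_{x_n}$ and $C_{x_0}\cdots C_{x_n}$, so it is again multiplicative.
\end{proof}

\subsection{Trees}\label{sus:trees}
Let $(G,T)$ be as in Convention~\ref{conv:tree}. Edges are oriented, and $\bar e$ is the reverse of $e$. Removing $e$ and $\bar e$ from $T$ leaves two half-trees. We write $T_e^-$ for the one containing the origin of $e$, and $T_e^+$ for the other. A \emph{geodesic} $(e_0,\ldots,e_n)$ is a path of edges without backtracking.

Let $X$ be the graph whose vertices are the pairs $\{e,\bar e\}$, two pairs being adjacent if they are distinct and share an endpoint. Every geodesic defines a path in $X$ without repeated vertices, and any two vertices of $X$ are joined by such a path.

The action is \emph{weakly locally $\infty$-transitive} if, for each vertex $a$ of $T$, any two geodesics that start at $a$ and have the same image in $G\backslash T$ lie in the same $G_a$-orbit. In this case we set $C_e:=G_e$.

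For $k\geq1$, let instead $C_e$ be the pointwise stabiliser of the set of vertices at distance at most $k-1$ from an endpoint of $e$. Let $C_e^\pm$ be the subgroup of $C_e$ that fixes $T_e^\pm$ pointwise. The action is \emph{$(\mathrm P_k)$-closed} if $G$ is a closed subgroup of $\Aut(T)$ and $C_e=C_e^-C_e^+$ for every edge $e$ (cf.~\cite{bew}). If $e$ precedes $f$ on a geodesic, then
\begin{equation}\label{eq:mono}
C_f^-\leq C_e^-\quad\text{and}\quad C_e^+\leq C_f^+ .
\end{equation}
Indeed, $T_e^-\subseteq T_f^-$, and a vertex of $T_f^+$ is at least as close to $f$ as to $e$. This gives the first inclusion, and the second is symmetric.

\begin{prop}\label{prop:tree}
In both cases every geodesic is multiplicative. Hence $G$ has the factorisation property.
\end{prop}

\begin{proof}
Let $(e_0,\ldots,e_n)$ be a geodesic and $0<j<n$. We check the condition of Lemma~\ref{lem:mult}(i). In the $(\mathrm P_k)$-closed case, \eqref{eq:mono} gives $C_{e_j}=C_{e_j}^-C_{e_j}^+\subseteq C_{e_0}C_{e_{j+1}}$.

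In the other case, let $g\in G_{e_j}$. The geodesics $(e_0,\ldots,e_j,e_{j+1})$ and $(e_0,\ldots,e_j,ge_{j+1})$ have the same image in $G\backslash T$, so some $h\in G$ maps the first to the second. Then $h\in G_{e_0}$ and $h^{-1}g\in G_{e_{j+1}}$.
\end{proof}

For $k=1$ and for weakly locally $\infty$-transitive actions, this is the factorisation used in~\cite[Section~4]{mar} to compute the sizes of double cosets.

\subsection{Buildings}\label{sus:build}
We refer to~\cite{ab} for buildings. Let $\Delta$ be a thick locally finite building of type $(W,S)$ with Weyl distance $\delta$. Let $G$ act on $\Delta$ with compact open chamber stabilisers. The action is \emph{Weyl-transitive} if $G$ is transitive on the ordered pairs of chambers at each given Weyl distance. Let $X$ be the chamber graph of $\Delta$, and set $C_x:=G_x$.

\begin{prop}\label{prop:build}
If the action is Weyl-transitive, then every minimal gallery is multiplicative. Hence $G$ has the factorisation property.
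\end{prop}

\begin{proof}
Let $(x_0,\ldots,x_n)$ be a minimal gallery, $0<j<n$ and $g\in G_{x_j}$. The galleries $(x_0,\ldots,x_j,x_{j+1})$ and $(x_0,\ldots,x_j,gx_{j+1})$ have the same reduced type. Hence $\delta(x_0,gx_{j+1})=\delta(x_0,x_{j+1})$, and there is $h\in G_{x_0}$ with $hx_{j+1}=gx_{j+1}$. So $g\in G_{x_0}G_{x_{j+1}}$, and Lemma~\ref{lem:mult}(i) applies.
\end{proof}

\section{Products of projections}\label{s:proj}
In this section we assume Setting~[X]. The paths need not be multiplicative.

\begin{defn}
Let $L\geq1$. A path $(x_0,\ldots,x_n)$ is \emph{$L$-generating} if $(x_j,\ldots,x_{j+L})$ is generating for every $0\leq j\leq n-L$.
\end{defn}

The second inequality of the next lemma is the key estimate. It holds because $G$ is generated by compact subgroups.

\begin{lem}\label{lem:bil}
Let $\Phi$ be a finite generating set of vertices and $Q\subseteq G$ a compact set. Then there is $c>0$ such that, for every representation $(\pi,\caH)$ and all $g\in Q$ and $v,w\in\caH$,
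\begin{align}
\|\pi(g)v-v\|&\leq c\,D_\Phi(v),\label{eq:lin}\\
|\ip{\pi(g)v-v}{w}|&\leq c\,D_\Phi(v)\,D_\Phi(w).\label{eq:bil}
\end{align}
Moreover, for every finite non-empty set of vertices $\Psi$ there is $c'>0$ such that $D_\Psi\leq c'D_\Phi$.
\end{lem}

\begin{proof}
The set $\Sigma=\bigcup_{x\in\Phi}C_x$ is a symmetric open neighbourhood of $1$ that generates $G$. So $Q\subseteq\Sigma^m$ for some $m$. For $k\in C_x$ we have
\[
\pi(k)-1=(1-P_x)(\pi(k)-1)(1-P_x).
\]
Hence, for $k\in\Sigma$,
\begin{equation}\label{eq:onestep}
\|\pi(k)v-v\|\leq2D_\Phi(v)\quad\text{and}\quad|\ip{\pi(k)v-v}{w}|\leq2D_\Phi(v)D_\Phi(w).
\end{equation}
The first inequality gives $\|\pi(h)v-v\|\leq2mD_\Phi(v)$ for all $h\in\Sigma^m$, which proves~\eqref{eq:lin}. It also gives
\[
D_\Phi(\pi(h)w)\leq D_\Phi(w)+\|\pi(h)w-w\|\leq(2m+1)D_\Phi(w),\quad\forall\,h\in\Sigma^m.
\]
Write $g=k_1\cdots k_m$ with $k_i\in\Sigma$, and put $h_0=1$ and $h_i=k_1\cdots k_i$. Then $\pi(g)-1=\sum_{i=1}^m\pi(h_{i-1})(\pi(k_i)-1)$. By~\eqref{eq:onestep},
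\[
|\ip{\pi(g)v-v}{w}|\leq\sum_{i=1}^m2D_\Phi(v)\,D_\Phi(\pi(h_{i-1}^{-1})w)\leq2m(2m+1)D_\Phi(v)D_\Phi(w).
\]
For the last claim, apply~\eqref{eq:lin} with $Q=\bigcup_{x\in\Psi}C_x$ and average over each $C_x$.
\end{proof}

\begin{lem}\label{lem:loss}
Let $(x_0,\ldots,x_n)$ be a path, let $v\in\caH$, and put $u_j=P_{x_j}\cdots P_{x_0}v$. For $0\leq j\leq n-L$ and $\Phi_j=\{x_j,\ldots,x_{j+L}\}$, we have
\[
D_{\Phi_j}(u_j)^2\leq L\big(\|u_j\|^2-\|u_{j+L}\|^2\big).
\]
\end{lem}

\begin{proof}
Let $j\leq i\leq j+L$. The vector $u_i$ lies in the range of $P_{x_i}$, so
\[
\|u_j-P_{x_i}u_j\|\leq\|u_j-u_i\|\leq\sum_{l=j}^{j+L-1}\|u_l-u_{l+1}\|.
\]
As $u_{l+1}$ is an orthogonal projection of $u_l$, we have $\|u_l-u_{l+1}\|^2=\|u_l\|^2-\|u_{l+1}\|^2$. The Cauchy--Schwarz inequality gives the claim.
\end{proof}

\begin{thm}\label{thm:proj}
Let $(\pi,\caH)$ be a representation without non-zero invariant vectors. Let $L\geq1$, $v\in\caH$ and $\varepsilon>0$. Then there is $n_0$ such that
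\[
\|P_{x_n}\cdots P_{x_1}P_{x_0}v\|\leq\varepsilon
\]
for every $L$-generating path $(x_0,\ldots,x_n)$ with $x_0=o$ and $n\geq n_0$.
\end{thm}

\begin{proof}
We may assume that $\|v\|\leq1$. We may also assume that there is a finite generating set of vertices $\Phi$, since otherwise the statement is vacuous. Write $D=D_\Phi$, and let $\Omega\ni o$ be a set of representatives of the $G$-orbits of vertices.

Consider an $L$-generating path $(x_0,\ldots,x_n)$ with $x_0=o$ and $N:=n-L\geq1$. Define $u_j$ and $\Phi_j$ as in Lemma~\ref{lem:loss}. Choose $g_j\in G$, with $g_0=1$, such that $y_j:=g_j^{-1}x_j\in\Omega$, and put
\[
w_j:=\pi(g_j^{-1})u_j.
\]
The norms $\|w_j\|=\|u_j\|$ are non-increasing. None of the constants below depends on the path.

\emph{Step 1: the numbers $D(w_j)$ are square-summable.} For $j\leq N$, the set $g_j^{-1}\Phi_j$ is generating and lies in the $L$-neighbourhood of $\Omega$. There are only finitely many such sets. By the last claim of Lemma~\ref{lem:bil}, there is $c_1$ with
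\[
D(w_j)\leq c_1D_{g_j^{-1}\Phi_j}(w_j)=c_1D_{\Phi_j}(u_j).
\]
Summing the inequalities of Lemma~\ref{lem:loss}, we obtain
\begin{equation}\label{eq:sum}
\sum_{j=0}^{N}D(w_j)^2\leq M:=c_1^2L^2.
\end{equation}

\emph{Step 2: the increments.} For $j<n$ we have
\[
w_{j+1}=P_{y_{j+1}}\pi(g_{j+1}^{-1}g_j)w_j=\int_{C_{y_{j+1}}}\pi(kg_{j+1}^{-1}g_j)w_j\,dk.
\]
Each element $kg_{j+1}^{-1}g_j$ maps $y_j$ to a neighbour of $y_{j+1}$. So it lies in the compact set $Q=\{g\in G\mid d(g\Omega,\Omega)\leq1\}$. By~\eqref{eq:bil}, there is $c_2$ with
\begin{equation}\label{eq:incr}
|\ip{w_{j+1}-w_j}{w}|\leq c_2\,D(w_j)\,D(w),\quad\forall\,w\in\caH.
\end{equation}

\emph{Step 3: a good index.} Let $H_N=\sum_{j=1}^N1/j$. By~\eqref{eq:sum}, there is $1\leq m\leq N$ such that
\begin{equation}\label{eq:good}
m\,D(w_m)^2\leq M/H_N.
\end{equation}
We apply~\eqref{eq:incr} with $w=w_m$ and sum over $j<m$. By the Cauchy--Schwarz inequality, \eqref{eq:sum} and~\eqref{eq:good},
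\begin{equation}\label{eq:first}
|\ip{w_m-w_0}{w_m}|\leq c_2D(w_m)\sum_{j=0}^{m-1}D(w_j)\leq c_2D(w_m)\sqrt{mM}\leq\frac{c_2M}{\sqrt{H_N}}.
\end{equation}

\emph{Step 4: conclusion.} A vector orthogonal to $\sum_{x\in\Phi}(1-P_x)\caH$ is fixed by $C(\Phi)=G$, so it is zero. Hence this sum of subspaces is dense. The vector $w_0=P_ov$ does not depend on the path. We may therefore fix $a_x\in\caH$, for $x\in\Phi$, such that
\[
\Big\|w_0-\sum_{x\in\Phi}(1-P_x)a_x\Big\|\leq\varepsilon^2/2.
\]
Put $c_3=\sum_{x\in\Phi}\|a_x\|$. Then $|\ip{w_0}{w_m}|\leq\varepsilon^2/2+c_3D(w_m)$. Together with~\eqref{eq:good} and~\eqref{eq:first}, this gives
\[
\|u_n\|^2\leq\|w_m\|^2\leq\frac{\varepsilon^2}{2}+\frac{c_3\sqrt M+c_2M}{\sqrt{H_N}}.
\]
Since $H_N\to\infty$, the right-hand side is at most $\varepsilon^2$ for all large $n$.
\end{proof}

\section{The Howe--Moore property}\label{s:hm}
We keep Setting~[X]. We first turn Theorem~\ref{thm:proj} into a criterion for mixing. We then show that the hypotheses of Theorem~A force every long path without repeated vertices to be generating.

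\subsection{A criterion for mixing}
For a smooth vector $v$, the span of $\pi(C_o)v$ has finite dimension $r(v)$. Let $A_v$ be the orthogonal projection onto this span. It is a $C_o$-fixed vector of $\pi\otimes\bar\pi$, and $\|A_v\|_2^2=r(v)$.

\begin{lem}\label{lem:tensor}
Let $v,w$ be smooth unit vectors of a representation $\pi$. Let $g\in G$, and let $(x_0,\ldots,x_n)$ be a multiplicative path from $o$ to $go$. Then
\[
|\ip{\pi(g)v}{w}|^2\leq r(v)^{1/2}\,\|P_{x_n}\cdots P_{x_0}A_w\|_2,
\]
where the projections $P_x$ are taken in $\sigma=\pi\otimes\bar\pi$.
\end{lem}

\begin{proof}
We have
\[
|\ip{\pi(g)v}{w}|^2\leq\|A_w\pi(g)A_v\|_2^2=\ip{\sigma(g)A_v}{A_w}.
\]
The vector $\sigma(g)A_v$ is fixed by $C_{go}$, and $A_w$ is fixed by $C_o$. So the right-hand side equals $\ip{\sigma(g)A_v}{P_{x_n}P_{x_0}A_w}$. Now apply Lemma~\ref{lem:mult}(ii).
\end{proof}

\begin{thm}\label{thm:crit}
Assume that, for some $L\geq1$, any two vertices of $X$ are joined by a multiplicative $L$-generating path. Then every weakly mixing representation of $G$ is mixing.
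\end{thm}

\begin{proof}
Let $\pi$ be weakly mixing. By Fact~\ref{fact:rep}, it suffices to consider smooth unit vectors $v,w$, and $\pi\otimes\bar\pi$ has no non-zero invariant vector. For $g\in G$, join $o$ to $go$ by a multiplicative $L$-generating path. Its length is at least $d(o,go)$, which tends to infinity as $g\to\infty$. We apply Theorem~\ref{thm:proj} to the vector $A_w$ of $\pi\otimes\bar\pi$. Lemma~\ref{lem:tensor} then gives $\ip{\pi(g)v}{w}\to0$.
\end{proof}

\subsection{Long paths are generating}
\begin{prop}\label{prop:gen}
Assume that every proper open subgroup of $G$ is compact, and that $G$ has no compact open normal subgroup. Then there is $L\geq1$ such that every path of length $L$ without repeated vertices is generating.
\end{prop}

\begin{proof}
In this proof, paths and rays have no repeated vertices. The group $G$ is not compact, and its only open normal subgroup is $G$ itself. The kernel of the modular function is open and normal, so $G$ is unimodular. Let $\mu$ be a Haar measure.

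We use the following consequence of K\"onig's lemma twice.
\begin{itemize}
\item[($*$)] Let $\mathcal S$ be a $G$-invariant set of paths which is closed under taking initial segments and contains arbitrarily long paths. Then there is a ray all of whose finite initial segments lie in $\mathcal S$.
\end{itemize}

Suppose that the statement fails. Then there are arbitrarily long paths $\mathfrak p$ with $C(\mathfrak p)$ compact. By~($*$), there is a ray $\frr$ such that $C(\frr)$ is an increasing union of compact open subgroups. Since $G$ is compactly generated and not compact, $C(\frr)\neq G$. Hence $C(\frr)$ is compact.

The measure of a compact group of the form $C(\frr)$ is a positive integer multiple of one of the finitely many numbers $\mu(C_x)$. So we may choose the ray $\frr=(x_0,x_1,\ldots)$ such that $O:=C(\frr)$ is compact and has minimal measure.

We claim that there is $m$ such that
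\begin{equation}\label{eq:window}
C(x_i,\ldots,x_{i+m})=O,\quad\forall\,i\geq0.
\end{equation}
Otherwise, arbitrarily long segments of $\frr$ generate proper subgroups of $O$. The set of paths $\mathfrak p$ with $\mu(C(\mathfrak p))\leq\mu(O)/2$ then contains arbitrarily long paths, and it is $G$-invariant by unimodularity. By~($*$), there is a ray $\frr'$ with $\mu(C(\frr'))\leq\mu(O)/2$. An open subgroup of finite measure is compact, so this contradicts the choice of $\frr$.

There are finitely many $G$-orbits of paths of length $m$. So infinitely many of the segments $(x_i,\ldots,x_{i+m})$ lie in one orbit. By~\eqref{eq:window}, an element of $G$ mapping one of them to another normalises $O$. Hence the normaliser of $O$ has an infinite orbit on $X$. It is thus a non-compact open subgroup, and so it equals $G$. Then $O$ is a compact open normal subgroup, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~A]
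The condition is necessary by Lemma~\ref{lem:nec}. Conversely, assume that every proper open subgroup is compact. By Lemma~\ref{lem:mult}(iii) and Proposition~\ref{prop:gen}, Theorem~\ref{thm:crit} applies. The kernel of a finite-dimensional representation is open and normal, so it equals $G$. Hence a representation without non-zero invariant vectors is weakly mixing, and therefore mixing.
\end{proof}

\section{Groups acting on trees}\label{s:trees}
We use Convention~\ref{conv:tree} and the notation of Section~\ref{sus:trees}.

\begin{proof}[Proof of Theorem~B]
By Lemma~\ref{lem:nec}, we may assume that every proper open subgroup is compact. We may also assume that $G$ is not compact, since otherwise there is nothing to prove.

Suppose that $N$ is a compact open normal subgroup. The infinite discrete group $G/N$ acts on the tree of $N$-fixed points with finite stabilisers and finite quotient. It is therefore virtually free~\cite[\S II.2.6]{ser}, and so it has a proper infinite subgroup. The preimage of this subgroup in $G$ is proper, open and not compact, which is impossible. By Proposition~\ref{prop:tree} and Theorem~A, the group $G$ has the Howe--Moore property.

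Now let the action be $(\mathrm P_k)$-closed, and let $G$ act ergodically on a probability space $(Y,\nu)$. Fix a vertex $a$ of $T$. For $f_1,\ldots,f_r\in L^\infty(Y)$ we have to show that
\begin{equation}\label{eq:multi}
\int_Y\prod_{i=1}^rg_if_i\,d\nu\longrightarrow\prod_{i=1}^r\int_Yf_i\,d\nu
\end{equation}
as the minimal distance $\ell$ between the vertices $p_i=g_ia$ tends to infinity. We argue by induction on $r$, the case $r=1$ being clear. We may assume that the $f_i$ are real. Averaging them over a small compact open subgroup, we may also assume that they are fixed by the pointwise stabiliser of the ball of some radius $\rho$ about $a$.

First, some $p_i$ is at distance at least $\ell/2$ from the convex hull of the others. This is clear if $r=2$. If $r\geq3$, choose distinct $i,j\geq2$ such that the intersection $[p_1,b]$ of $[p_1,p_i]$ and $[p_1,p_j]$ is as long as possible. Exchanging $i$ and $j$ if necessary, $[b,p_i]$ has length at least $\ell/2$. By maximality, no $[p_1,p_l]$ with $l\neq i$ contains an edge of $[b,p_i]$. So $p_i$ is as required.

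After translating, we may assume that $g_i=1$. Put $f=f_i-\int f_i\,d\nu$ and $h=\prod_{l\neq i}g_lf_l$. By induction, it suffices to show that $\ip{f}{h}\to0$. Take the geodesic from $a$ to the convex hull of the other $p_l$, and delete its first and last $\rho$ edges. We obtain a geodesic $(e_0,\ldots,e_n)$ with $n\geq\ell/2-2\rho-1$, such that $f$ is fixed by $C_{e_0}^-$ and $h$ is fixed by $C_{e_n}^+$.

Let $P_e^\pm$ be the projection onto the $C_e^\pm$-fixed vectors of $L^2(Y)$. Then $P_{e_0}f=P_{e_0}^+f$ and $P_{e_n}h=P_{e_n}^-h$. The groups $C_{e_0}^+$ and $C_{e_n}^-$ have disjoint supports in $T$, so they commute. Using~\eqref{eq:mono}, we get
\[
\ip{P_{e_0}f}{P_{e_n}h}=\ip{P_{e_0}^+f}{P_{e_n}^-h}=\ip{P_{e_n}^-f}{P_{e_0}^+h}=\ip{f}{h}.
\]
By Proposition~\ref{prop:tree} and Lemma~\ref{lem:mult}(ii),
\[
|\ip{f}{h}|\leq\|P_{e_n}\cdots P_{e_0}f\|\prod_{l\neq i}\|f_l\|_\infty .
\]
There are finitely many possibilities for $i$ and $e_0$. By Proposition~\ref{prop:gen}, there is $L$ such that all geodesics are $L$-generating. Theorem~\ref{thm:proj}, applied to the functions of mean zero, now gives~\eqref{eq:multi}.
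\end{proof}

\begin{proof}[Proof of Corollary~C]
Let $e$ be an edge with endpoints $a$ and $b$. By hypothesis, $G_e$ is a proper subgroup of both $G_a$ and $G_b$.

Assume that $G$ has the Howe--Moore property, and let $G_e\lneq H\leq G_a$. The Bass--Serre tree of $H*_{G_e}G_b$ maps to $T$ locally injectively, hence injectively. So $\langle H,G_b\rangle$ is this amalgam. It is open and not compact, and it meets $G_a$ in $H$. By Lemma~\ref{lem:nec} it equals $G$, whence $H=G_a$. Thus $G=G_a*_{G_e}G_b$, and $G_e$ is maximal in $G_a$. By symmetry, $G_e$ is maximal in $G_b$.

The orbit of $e$ spans a $G$-invariant subtree $T'$. If a vertex outside $T'$ were adjacent to $T'$, its stabiliser would fix its neighbour in $T'$, contrary to the hypothesis. So $T'=T$. Hence $G\backslash T$ is as stated, and both local actions are primitive. If the local action at $a$ were regular, then $G_e$ would be normal in $G_a$ and $G$ would map onto the non-trivial finite group $G_a/G_e$. This is excluded by Lemma~\ref{lem:nec}. The same applies to $b$.

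Conversely, assume that the quotient and the local actions are as stated. In a primitive group that is not regular, distinct points have distinct maximal stabilisers. So the stabilisers of two consecutive edges of a geodesic generate the stabiliser of their common vertex. Since $G$ is generated by the stabilisers of any two adjacent vertices, every geodesic is $2$-generating. By Proposition~\ref{prop:tree} and Theorem~\ref{thm:crit}, every weakly mixing representation is mixing.

It remains to show that an open normal subgroup $N$ equals $G$, for then all finite-dimensional representations are trivial. The group $N$ contains the pointwise stabiliser of a ball, and hence that of every half-tree containing this ball. Edges from both $G$-orbits occur along any ray leaving the ball. So every half-tree has a translate containing the ball. Hence $N$ contains $C_f^-C_f^+=G_f$ for every edge $f$, and these subgroups generate $G$.

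Finally, the action of $U(F)^+$ is (P)-closed, its quotient consists of two vertices joined by one edge pair, and both local actions are equal to $F$~\cite[\S3.2]{bm1}.
\end{proof}

\begin{ex}
Let $F$ be primitive and not regular, and let $n_1,\ldots,n_r$ be the sizes of the orbits of a point stabiliser on the remaining points. Put $G=U(F)^+$ and $Z(s)=\sum_in_i^{-s}$. Counting the $G_e$-orbits of geodesics on either side of an edge $e$, we find
\[
\zeta_{G,G_e}(s)=1+2\sum_{n\geq1}Z(s)^n=\frac{1+Z(s)}{1-Z(s)}.
\]
The abscissa of convergence is the real solution of $Z(s)=1$. It vanishes exactly when $F$ is $2$-transitive, which is the case covered by~\cite{bm2}. The smallest new example of a group with the Howe--Moore property in this family arises from the dihedral group of order $10$ acting on $5$ points. There $Z(s)=2^{1-s}$, and the abscissa is $1$.
\end{ex}

\section{Groups acting on buildings}\label{s:build}
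Let $G$ act Weyl-transitively on $\Delta$ as in Section~\ref{sus:build}. The stabiliser $G_R$ of a residue $R$ is open, and it is transitive on the chambers of $R$.

\begin{lem}\label{lem:res}
\begin{itemize}
\item[(i)] Let $(x_0,\ldots,x_n)$ be a minimal gallery, and let $J$ be the set of types occurring in it. Then $C(x_0,\ldots,x_n)=G_R$, where $R$ is the $J$-residue of $x_0$.
\item[(ii)] If $R$ is a non-spherical residue, then $G_R$ has no compact open normal subgroup. In particular, $G_R$ is not compact.
\end{itemize}
\end{lem}

\begin{proof}
(i) Put $H=C(x_0,\ldots,x_n)$, so that $H\leq G_R$. Consider the panel containing $x_{i-1}$ and $x_i$. The stabiliser of each of these two chambers is transitive on the other chambers of the panel. By thickness, the whole panel lies in one $H$-orbit. So the orbit $Hx_0$ contains every $x_i$ and, for each $s\in J$, contains an $s$-panel. By $H$-invariance, it contains the $s$-panel of each of its chambers. Hence $Hx_0=R$. Since $G_{x_0}\leq H$, we get $H=G_R$.

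(ii) Let $N$ be a compact open normal subgroup of $G_R$, and let $x\in R$. The $N$-orbits on $R$ all have the same finite size $m$. So the $G_x$-orbits on $R$ have size at most $m\,|G_x:G_x\cap N|$. On the other hand, the chambers at a given Weyl distance of length $n$ from $x$ form one $G_x$-orbit, whose size is at least $2^n$ by thickness. Since $R$ is not spherical, $n$ can be arbitrarily large, a contradiction.
\end{proof}

Fix $L$ larger than the length of every element of every finite subgroup $W_J$, $J\subseteq S$. If $J$ is the set of types occurring in a minimal gallery of length $L$, then $W_J$ is infinite.

\begin{proof}[Proof of Theorem~D]
The implication (i)$\Rightarrow$(ii) is Lemma~\ref{lem:nec}.

(ii)$\Rightarrow$(iii): Suppose that $J\subsetneq S$ and that $W_J$ is infinite. Let $R$ be a $J$-residue. Since $W$ is infinite and irreducible, $W_J$ has infinite index in $W$~\cite{deo}. So there are infinitely many $J$-residues, and $G_R$ has infinite index in $G$. By Lemma~\ref{lem:res}(ii), the group $G_R$ is not compact, contrary to~(ii). For the equivalence of the two formulations of~(iii), see~\cite[Chapter~6]{hum}.

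(iii)$\Rightarrow$(i): Every type occurs in each minimal gallery of length $L$. By Lemma~\ref{lem:res}(i), all minimal galleries are $L$-generating. Now Proposition~\ref{prop:build} and Theorem~\ref{thm:crit} apply.

Finally, let $G$ be topologically simple. It is not discrete, by Lemma~\ref{lem:res}(ii). So its finite-dimensional representations are trivial, and~(i) is equivalent to the Howe--Moore property.
\end{proof}

\begin{ex}\label{ex:km}
Consider a Kac--Moody group over a finite field whose generalised Cartan matrix is indecomposable and of indefinite type. Let $G$ be the closure, in the automorphism group of the positive building, of the image of the subgroup generated by the root groups. The building is thick and locally finite, and $G$ is Weyl-transitive~\cite{ab}. Moreover, $G$ is simple~\cite{rem,marq}. By Theorem~D, the group $G$ has the Howe--Moore property if, and only if, its Weyl group is compact hyperbolic or infinite dihedral. For instance, one may take
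\[
\begin{pmatrix}2&-1&-1\\-1&2&-1\\-1&-2&2\end{pmatrix},
\]
whose Weyl group is the hyperbolic triangle group of type $(3,3,4)$.
\end{ex}

\begin{proof}[Proof of Theorem~E]
A vector as in~(a) is smooth, and its diagonal coefficient does not vanish at infinity. So~(a) and~(b) exclude each other. Assume that~(a) fails for $\pi$.

Let $R$ be a non-spherical residue. The kernel of a finite-dimensional representation of $G_R$ is open, and it is not compact by Lemma~\ref{lem:res}(ii). So the restriction of $\pi$ to $G_R$ is weakly mixing. By Fact~\ref{fact:rep}(ii), the representation $\sigma=\pi\otimes\bar\pi$ has no non-zero $G_R$-fixed vector.

Let $\Phi$ be a minimal gallery of length $L$. By Lemma~\ref{lem:res}(i), the compact set $\bigcup_{x\in\Phi}G_x$ generates the stabiliser $G_R$ of a non-spherical residue. As $G_R$ has property~(T), this set is a Kazhdan set for $G_R$~\cite[Proposition~1.3.2]{bhv}. By the first inequality of~\eqref{eq:onestep}, there is $0<\kappa<1$, independent of $\pi$, such that
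\[
D_\Phi(u)\geq\kappa\|u\|_2\quad\text{for every vector $u$ of $\sigma$.}
\]
There are finitely many $G$-orbits of such galleries, so we can use the same $\kappa$ for all of them.

Let $(x_0,\ldots,x_n)$ be a minimal gallery from $o$ to $go$, and put $u_j=P_{x_j}\cdots P_{x_0}A_w$. Lemma~\ref{lem:loss} gives
\[
\|u_{j+L}\|_2^2\leq(1-\kappa^2/L)\|u_j\|_2^2,\quad0\leq j\leq n-L.
\]
Hence $\|u_n\|_2^2\leq(1-\kappa^2/L)^{\lfloor n/L\rfloor}r(w)$. By Proposition~\ref{prop:build} and Lemma~\ref{lem:tensor},
\[
|\ip{\pi(g)v}{w}|\leq\big(r(v)r(w)\big)^{1/4}(1-\kappa^2/L)^{\lfloor n/L\rfloor/4}.
\]
This proves~(b), with $\theta=(1-\kappa^2/L)^{1/(4L)}$ and $c=\theta^{-L}$. Finally, the number of chambers at distance $n$ from $o$ grows at most exponentially in $n$. So the function $g\mapsto\theta^{\,d(o,go)}$ lies in $L^p(G)$ for all large $p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} P.~Abramenko and K.~S. Brown, \emph{Buildings: theory and applications}, Grad. Texts in Math. 248, Springer, 2008.

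\bibitem{bg} U.~Bader and T.~Gelander, \emph{Equicontinuous actions of semisimple groups}, Groups Geom. Dyn. \textbf{11} (2017), 1003--1039.

\bibitem{bew} C.~Banks, M.~Elder, and G.~A. Willis, \emph{Simple groups of automorphisms of trees determined by their actions on finite subtrees}, J.~Group Theory \textbf{18} (2015), 235--261.

\bibitem{bhv} B.~Bekka, P.~de~la Harpe, and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{bm1} M.~Burger and S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES \textbf{92} (2000), 113--150.

\bibitem{bm2} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

\bibitem{cdm} P.-E. Caprace and T.~De~Medts, \emph{Simple locally compact groups acting on trees and their germs of automorphisms}, Transform. Groups \textbf{16} (2011), 375--411.

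\bibitem{cm} P.-E. Caprace and T.~Marquis, \emph{Open subgroups of locally compact Kac--Moody groups}, Math. Z. \textbf{274} (2013), 291--313.

\bibitem{ccw} I.~Castellano, G.~Chinello, and Th.~Weigel, \emph{The Hattori--Stallings rank, the Euler--Poincar\'e characteristic and zeta functions of totally disconnected locally compact groups}, arXiv:2405.08105.

\bibitem{cio1} C.~Ciobotaru, \emph{A unified proof of the Howe--Moore property}, J.~Lie Theory \textbf{25} (2015), 65--89.

\bibitem{cio2} C.~Ciobotaru, \emph{The universal group of Burger--Mozes and the Howe--Moore property}, preprint, arXiv:1612.09427.

\bibitem{ccltv} R.~Cluckers, Y.~Cornulier, N.~Louvet, R.~Tessera, and A.~Valette, \emph{The Howe--Moore property for real and $p$-adic groups}, Math. Scand. \textbf{109} (2011), 201--224.

\bibitem{cow} M.~Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739, Springer, 1979, 132--178.

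\bibitem{deo} V.~V. Deodhar, \emph{On the root system of a Coxeter group}, Comm. Algebra \textbf{10} (1982), 611--630.

\bibitem{dj} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem{hmo} C.~Houdayer and B.~Morando, \emph{The type I conjecture for locally compact groups acting on trees}, arXiv:2611.34793.

\bibitem{hr} C.~Houdayer and S.~Raum, \emph{Locally compact groups acting on trees, the type I conjecture and non-amenable von Neumann algebras}, Comment. Math. Helv. \textbf{94} (2019), 185--219.

\bibitem{hm} R.~E. Howe and C.~C. Moore, \emph{Asymptotic properties of unitary representations}, J.~Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem{hum} J.~E. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem{km} E.~Kopeck\'a and V.~M\"uller, \emph{A product of three projections}, Studia Math. \textbf{223} (2014), 175--186.

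\bibitem{lm} A.~Lubotzky and S.~Mozes, \emph{Asymptotic properties of unitary representations of tree automorphisms}, Harmonic analysis and discrete potential theory, Plenum, 1992, 289--298.

\bibitem{mar} B.~Marchionna, \emph{Double-coset zeta functions for groups acting on trees}, arXiv:2409.01860.

\bibitem{marq} T.~Marquis, \emph{Abstract simplicity of locally compact Kac--Moody groups}, Compos. Math. \textbf{150} (2014), 713--728.

\bibitem{rem} B.~R\'emy, \emph{Topological simplicity, commensurator super-rigidity and non-linearities of Kac--Moody groups}, Geom. Funct. Anal. \textbf{14} (2004), 810--852.

\bibitem{sak} M.~Sakai, \emph{Strong convergence of infinite products of orthogonal projections in Hilbert space}, Appl. Anal. \textbf{59} (1995), 109--120.

\bibitem{ser} J-P. Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
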